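\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\lx}{\lessapprox}
\newcommand{\gx}{\gtrapprox}
\newcommand{\cH}{\mathcal H}
\newcommand{\Rad}{\operatorname{Rad}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\tin}{\text{ in }}
\newcommand{\off}{\text{ off }}

\title{\bf Slightly supercritical percolation in low dimensions:\\ Critical hyperscaling implies the scaling relations}
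\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive the near-critical scaling theory of Bernoulli bond percolation on $\Z^d$, for any $d\ge2$, from an assumption about the critical point alone. Suppose that the one-arm exponent $\rho$ exists uniformly over annuli and satisfies the hyperscaling relation $2\rho=d-2+\eta$, as is predicted for all $d\le 6$. We prove that a single length $L(p)$, given by Kesten's formula, then governs the finite clusters on both sides of $p_c$ as well as the density of the infinite cluster. It follows that if any one of the exponents $\beta,\gamma,\gamma',\Delta,\Delta',\nu,\nu'$ exists then they all do, and
\[
\nu=\nu',\qquad \gamma=\gamma'=\beta(\delta-1)=(2-\eta)\nu,\qquad \Delta=\Delta'=\beta\delta,\qquad d\nu=\gamma+2\beta .
\]
This extends Kesten's planar scaling relations to higher dimensions. The proof uses no box-crossing estimates and tolerates subpolynomial corrections, so that its scope includes the upper critical dimension. On $\Z^4$ the assumption holds as soon as $\eta$ exists and is not positive.
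\end{abstract}

\section{Introduction}

\textbf{Bernoulli bond percolation} on $\Z^d$, $d\ge 2$, is the random subgraph obtained by declaring each edge \textbf{open} with probability $p$, independently of the others. Its components are called \textbf{clusters}. We write $\bP_p$ for its law, $K_x$ for the cluster of $x$, and $K=K_0$. The density $\theta(p)=\bP_p(|K|=\infty)$ becomes positive at the \textbf{critical probability} $p_c\in(0,1)$. See \cite{Gri} for background.

The finite clusters are described by their moments and their \textbf{correlation length},
\[
m_k(p)=\bE_p\bigl[|K|^k;|K|<\infty\bigr],\qquad \xi(p)^2=\frac1{m_1(p)}\bE_p\Bigl[\sum_{x\in K}\|x\|^2;|K|<\infty\Bigr],
\]
where $\|\cdot\|$ is the supremum norm. It is conjectured that
\[
m_k(p)=|p-p_c|^{-\gamma-(k-1)\Delta+o(1)}\quad\text{and}\quad \xi(p)=|p-p_c|^{-\nu+o(1)}\qquad\text{as }p\uparrow p_c,
\]
that the same holds with exponents $\gamma',\Delta',\nu'$ as $p\downarrow p_c$, and that
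\[
\theta(p)=(p-p_c)^{\beta+o(1)},\qquad \bP_{p_c}(|K|\ge n)=n^{-1/\delta+o(1)},\qquad \bP_{p_c}(0\lr x)=\|x\|^{2-d-\eta+o(1)}.
\]
The central prediction of scaling theory is that for $d\le 6$ these exponents satisfy
\begin{equation}\label{eq:relations}
\nu=\nu',\qquad \gamma=\gamma'=\beta(\delta-1)=(2-\eta)\nu,\qquad \Delta=\Delta'=\beta\delta,\qquad d\nu=\gamma+2\beta .
\end{equation}
In particular, finite clusters at $p_c+\eps$ should be about as large as clusters at $p_c-\eps$.

Kesten \cite{Kes} proved such relations in the plane, under the assumption that the exponents defined at $p_c$ exist; see also \cite{DMT,SW}. His proof depends on planar duality, on Russo--Seymour--Welsh estimates, and on the separation of arms. Beyond the plane, progress on the slightly supercritical regime has mostly concerned mean-field settings. Hutchcroft \cite{Hut} proved $\gamma=\gamma'=1$ and $\Delta=\Delta'=2$ for nonamenable graphs under a condition that has since been verified for all quasi-transitive ones \cite{OAI}. For large $d$, where the lace expansion applies \cite{HS,FH}, several supercritical exponents were recently computed in \cite{GHL,OneArm}. In all these cases the relations between exponents are checked by finding their values, which is not an option in low dimensions.

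The proof of the Kozma--Nitzan conjecture \cite{KN} has opened up the intermediate dimensions \emph{at} criticality. Feng \cite{Feng} proved that the one-arm probability decays polynomially, and in three dimensions \cite{3D} establishes quasi-multiplicativity and the hyperscaling relations among the exponents defined at $p_c$. Relating these exponents to those defined \emph{near} $p_c$ is a separate problem. Here there are general inequalities (see e.g.\ \cite{HutExp}), and there is the finite-size scaling theory of Borgs, Chayes, Kesten and Spencer \cite{BCKS1,BCKS2}, which takes its near-critical input as a list of postulates.

The purpose of this paper is to show that no near-critical postulate is needed, in any dimension. We know of no earlier derivation of \eqref{eq:relations} for $d=4,5,6$ from assumptions made only at $p_c$.

\subsection{Statement of results}

Let $\La_r(x)=\{y:\|y-x\|\le r\}$ and $\partial\La_r(x)=\{y:\|y-x\|=r\}$, omitting $x$ when $x=0$. Put
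\[
\pi_p(r,R)=\bP_p(\La_r\lr\partial\La_R),\qquad \pi_p(R)=\bP_p(0\lr\partial\La_R),\qquad \tau_p(x)=\bP_p(0\lr x).
\]
We say that \textbf{critical hyperscaling} holds with exponent $\rho>0$ if
\begin{equation}\label{H}
\max_{1\le r\le R}\,(R/r)^{\rho}\,\pi_{p_c}(r,R)\le R^{o(1)}\qquad\text{and}\qquad \tau_{p_c}(x)\ge\|x\|^{-2\rho-o(1)} \tag{H}
\end{equation}
as $R,\|x\|\to\infty$. The reverse bounds follow from $\pi(R)\le\pi(r)\pi(r,R)$ and $\tau(x)\le\pi(\|x\|/3)^2$. Thus \eqref{H} says that the one-arm exponent exists for annuli and equals $(d-2+\eta)/2$. It is predicted to hold exactly when $d\le6$. It does not require crossing probabilities to stay away from $1$, and for $d=6$ they are not expected to.

Let $\pi^{(2)}_p(r)$ be the \textbf{two-arm probability}: the probability that, in $\La_r$ with the edge $\{0,e_1\}$ removed, $0$ and $e_1$ are both connected to $\partial\La_r$ but not to each other. Following Kesten, define
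\[
L(p)=\min\bigl\{r\ge1:\ |p-p_c|\,r^d\,\pi^{(2)}_{p_c}(r)\ge1\bigr\}.
\]
This length is symmetric about $p_c$. We write $\Rad(K)=\sup_{x\in K}\|x\|$.

\begin{thm}[The distribution of near-critical clusters]\label{thm:main}
Let $d\ge2$ and assume \eqref{H}. Then $L=L(p)$ lies between two positive powers of $|p-p_c|^{-1}$ for $p$ near $p_c$, and
\[
\theta(p)=L^{-\rho+o(1)}\qquad\text{as }p\downarrow p_c.
\]
Moreover, for each $b>0$ and $A<\infty$, the following hold uniformly in $r$ and $n$ as $p\to p_c$ from either side:
\begin{align*}
\bP_p(r\le\Rad(K)<\infty)\ &\begin{cases}=r^{-\rho}L^{o(1)}&\text{if }1\le r\le L^{1-b},\\ \le r^{-A}&\text{if }r\ge L^{1+b},\end{cases}\\
\bP_p(n\le|K|<\infty)\ &\begin{cases}=n^{-\rho/(d-\rho)}L^{o(1)}&\text{if }1\le n\le L^{d-\rho-b},\\ \le n^{-A}&\text{if }n\ge L^{d-\rho+b}.\end{cases}
\end{align*}
\end{thm}

\begin{corollary}[The scaling relations]\label{cor:main}
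Assume \eqref{H}. As $p\to p_c$ from either side,
\[
\xi(p)=L(p)^{1+o(1)}\qquad\text{and}\qquad m_k(p)=L(p)^{k(d-\rho)-\rho+o(1)}\quad\text{for each }k\ge1 .
\]
The exponents $\delta=d/\rho-1$ and $\eta=2-d+2\rho$ exist. If one of $\beta,\gamma,\gamma',\Delta,\Delta',\nu,\nu'$ exists, then they all exist and \eqref{eq:relations} holds. This is the case, with $\nu=1/(d-\rho_2)$, if $\pi^{(2)}_{p_c}(r)=r^{-\rho_2+o(1)}$.
\end{corollary}

When $\rho\le1$, the hypothesis reduces to the existence of $\eta$.

\begin{prop}\label{prop:eta}
If $\tau_{p_c}(x)=\|x\|^{-2\rho+o(1)}$ with $0<\rho\le1$, then \eqref{H} holds.
\end{prop}

We always have $\rho>0$ by \cite{Feng}, and $2\rho\le d-1$ by Hammersley's bound $\sum_{x\in\partial\La_r}\tau_{p_c}(x)\ge1$. So the proposition applies whenever $\eta$ exists and $d\le3$, where much sharper critical estimates are known \cite{3D}. It also applies to $\Z^4$ if $\eta$ exists and $\eta\le0$; numerically $\eta\approx-0.09$ there. We stress that we do not prove the existence of any exponent at $p_c$, so that our results are conditional, as Kesten's exponent relations are.

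\subsection{About the proofs and organization}

Under \eqref{H} every estimate carries a subpolynomial loss, and a closed surface may be far too expensive to build. We must therefore do without the usual tools for separating arms.

\begin{enumerate}[leftmargin=*]
\item In Section~\ref{sec:inside} we show that critical estimates persist inside the scaling window. The main observation is that the number of pivotal edges can be bounded \emph{with overwhelming probability} using independence alone. The bound then survives conditioning on any event of polynomial probability, and this replaces quasi-multiplicativity in Kesten's stability argument.
\item In Section~\ref{sec:gluing} we prove that all open paths have dimension at least $\rho$. With an inequality of Feng, this lets us glue connections. For $\rho\le1$ every path has this property, but for the values of $\rho$ predicted when $d=5,6$ a straight line does not.
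\item Section~\ref{sec:outside} is the core of the paper. We show that a pivotal box gives rise to the expected number of pivotal edges, however the two clusters approach it. This is a renormalized Aizenman--Grimmett inequality \cite{AG}, which we prove by sliding whole clusters into contact. It implies that the model is off-critical beyond the window.
\item We complete the proofs in Section~\ref{sec:completing} and list some remaining questions in Section~\ref{sec:persp}.
\end{enumerate}

\paragraph{Conventions.} In Sections~\ref{sec:inside}--\ref{sec:outside} a scale $\ell$ tends to infinity along some sequence. Other objects may depend on $\ell$, and all estimates are uniform in them. A quantity is \textbf{negligible} if it is $O(\ell^{-A})$ for every $A$. An event holds \textbf{with overwhelming probability} (w.o.p.) if its complement has negligible probability. We write
\[
X\lx Y\qquad\text{if}\qquad X\le\ell^{o(1)}Y+\text{a negligible quantity},
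\]
and $X\approx Y$ if $X\lx Y\lx X$. By diagonalization, if $X\le\ell^bY$ w.o.p.\ for each $b>0$, then $X\lx Y$ w.o.p.

The letter $D$ denotes a function of the form $\ell^{o(1)}$ tending to infinity, which we enlarge finitely many times. A scale is \textbf{mesoscopic} if it is of the form $\ell^{1-o(1)}$ and at most $\ell$. Given a mesoscopic $R$ and $\kappa=\ell^{-o(1)}$, we can always find a mesoscopic $r$ with $\ell^{o(1)}(r/R)^\rho\le\kappa$. Locating a point of $\La_\ell$ to mesoscopic precision by the pigeonhole principle costs a factor $\ell^{o(1)}$. We ignore the rounding of radii. ``Off $S$'' means ``without using a vertex of $S$'', and $\langle x\rangle=\|x\|\vee1$.

\paragraph{Tools.} Besides Russo's formula and the Harris and BK inequalities, we use the following three results.

\begin{thm}[Feng \cite{Feng}]\label{thm:feng}
Consider percolation on a finite graph. Let $X,A,T$ be sets of vertices with $X\cap A=\emptyset$, and let $\mathcal B$ be a set of paths. Suppose that $\bP(X\cup\Gamma\nlr T)\le f$ for every fixed self-avoiding path $\Gamma\notin\mathcal B$ from $X$ to $A$. If $\zeta$ is the probability that some path of $\mathcal B$ is open, then
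\[
\bP(X\lr A,\ X\nlr T)\le f^{1/3}\bP(X\lr A)+\zeta,\quad\text{and hence}\quad \bP(X\lr T)\ge\tfrac13(1-f)\bP(X\lr A)-\zeta .
\]
\end{thm}

For $\mathcal B=\emptyset$ this is \cite[Theorem 2]{Feng}, with $X$ contracted to a vertex. The proof there selects a random \emph{open} path $\Gamma$ and shows that, given $\Gamma$, the probability of missing $T$ is at most the cube root of the corresponding probability for the fixed path $\Gamma$. Averaging gives the stated form. We apply it on infinite graphs by exhaustion.

\emph{Finner's inequality} \cite{Fin} states that if events $E_i$ are determined by sets of edges that cover each edge at most $k$ times, then $\bP(\bigcap E_i)\le\prod\bP(E_i)^{1/k}$.

The \emph{OSSS inequality} \cite{OSSS} concerns an event $F$ in a finite product space and a randomized algorithm that determines it. It states that $\bP(F)(1-\bP(F))\le\sum_i\bP(i\text{ is queried})\operatorname{Inf}_i$, where $\operatorname{Inf}_i$ is the probability that resampling coordinate $i$ changes $\mathbf 1_F$.

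\section{Estimates inside the scaling window}\label{sec:inside}

\subsection{Counting pivotal edges}

The next lemma is related to the moment bounds of \cite{Ngu,BCKS1}, but it needs no regularity of the probabilities involved.

\begin{lemma}\label{lem:count}
Let $n\le\ell$ and $W\ge1$. For $x\in\La_n$ and $1\le s\le n$, let $E(x,s)$ be an event, decreasing in $s$, with $\bP(E(x,s))\le Ws^{-d}$. Suppose that events whose boxes $\La_s(x)$ are disjoint are mutually independent. Then the number $N$ of $x\in\La_n$ for which $E(x,n)$ holds satisfies $N\lx W$ w.o.p.
\end{lemma}

\begin{proof}
Fix $k\ge1$. Call $(x_0,\dots,x_k)$ a \emph{chain} if the distances $s_i=\|x_i-x_0\|$, $i\ge 1$, are positive and satisfy $s_{i+1}\le s_i/10$.

Every set $S_1$ of $20^{dk}$ points contains a chain. Indeed, choose $S_1\supseteq\dots\supseteq S_k$ with $\diam S_{i+1}\le\diam S_i/20$ and $|S_{i+1}|\ge20^{-d}|S_i|$. Then pick $x_0\in S_k$, and $x_i\in S_i$ at distance at least $\diam S_i/2$ from $x_0$. By double counting, any $N\ge20^{dk}$ points contain at least $c_kN^{k+1}$ chains.

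The boxes $\La_{s_i/2}(x_i)$ of a chain are disjoint, so
\[
\bE[N^{k+1}]\le C_k+C_kn^d\Bigl(\sum_{0<\|x\|\le2n}W\|x\|^{-d}\Bigr)^k\le C_k'\ell^d(W\log\ell)^k .
\]
Since $k$ is arbitrary, Markov's inequality gives the claim.
\end{proof}

Let $\mathscr T(e,r)$ be the two-arm event to distance $r$ at the edge $e$, and put
\[
W_p=W_p(\ell)=1\vee\max_{r\le\ell}r^d\pi_p^{(2)}(r).
\]

\begin{corollary}\label{cor:piv}
Under $\bP_p$, the following hold w.o.p.
\begin{enumerate}[label=(\roman*)]
\item For every $r\le\ell$, every box of radius $r$ contains $\lx W_p$ edges $e$ of $\La_{2\ell}$ for which $\mathscr T(e,r)$ holds.
\item For all vertices $u,v$, there are $\lx W_p$ edges of $\La_{2\ell}$ that are pivotal for $\{u\lr v\}$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (i) is Lemma~\ref{lem:count} and a union bound. A pivotal edge at distance $r$ from $\{u,v\}$ satisfies $\mathscr T(e,r\wedge\ell)$, so (ii) follows by summing (i) over dyadic $r$.
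\end{proof}

An open edge that is pivotal for a connection between two sets is also pivotal for the connection between the ends of any open path realizing it. So (ii) bounds the number of such edges as well.

\subsection{Stability}

We say that $p$ is \textbf{$\ell$-critical} if
\begin{align}
\pi_p(r,R)&\approx(r/R)^\rho&&\text{for }1\le r\le R\le\ell,\label{C1}\\
\tau_p(x)&\gx\langle x\rangle^{-2\rho}&&\text{for }\|x\|\le10\ell/D.\label{C2}
\end{align}
Hypothesis \eqref{H}, which we assume from now on, implies that $p_c$ is $\ell$-critical. By \eqref{C1} and the independence of disjoint annuli,
\begin{equation}\label{eq:pair}
\bP_p\bigl(x\lr\partial\La_R(x),\ y\lr\partial\La_R(y)\bigr)\lx\langle x-y\rangle^{-\rho}R^{-\rho}\qquad\text{if }R\le\ell,\ \|x-y\|=O(R).
\end{equation}
After enlarging $D$, an $\ell$-critical $p$ therefore satisfies $\pi_p(10r,Dr/10)\le1/2$ for $r\le \ell/D$, and
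\begin{equation}\label{eq:local}
\bP_p\bigl(0\lr x,\ K\subseteq\La_{Dr/2}\bigr)\gx r^{-2\rho}\qquad\text{if }\|x\|\le10r,\ 1\le r\le\ell/D .
\end{equation}

We will also track a version of the two-arm event in which one cluster is finite:
\[
\mathscr G(n)=\{n/D\le\Rad(K)<n/10,\ e_1\lr\partial\La_n\},\qquad D\le n\le\ell .
\]

\begin{prop}\label{prop:stab}
Write $W=W_{p_c}(\ell)$, and suppose that $\eps W\le\ell^{-c'}$ for a fixed $c'>0$. Then every $p$ with $|p-p_c|\le\eps$ is $\ell$-critical and satisfies $W_p\lx W$ and $\bP_p(\mathscr G(n))\gx\pi^{(2)}_{p_c}(\ell)$ for $D\le n\le\ell$.
\end{prop}

\begin{proof}
Let $I$ be the largest interval with $p_c\in I\subseteq[p_c-\eps,p_c+\eps]$ on which $W_p\le\ell^{c'/2}W$. By Gr\"onwall's inequality, if $\psi\ge0$ satisfies $\psi'\lx W_p\psi$ on $I$, then $\psi(q)\lx\psi(p)$ for all $p<q$ in $I$. The analogous statement holds for a bound on $-\psi'$.

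By Russo's formula and Corollary~\ref{cor:piv}, the bound on $\psi'$ holds for $\psi(p)=\pi_p(r,R)$. Together with monotonicity this gives \eqref{C1} on $I$. It also holds for the probability in \eqref{eq:local}, since closing an edge can destroy that event only by disconnecting $0$ from $x$. This gives \eqref{C2} for $p<p_c$ in $I$, and for $p>p_c$ it holds by monotonicity.

Now let $g(p)=\bP_p(\mathscr G(n))$ and $r=n/D$, and put
\[
\mathscr G'=\{0\lr\partial\La_r,\ e_1\lr\partial\La_n,\ 0\nlr e_1\tin\La_n\}.
\]
Condition on the cluster of $e_1$ in $\La_n$. Off this cluster, the probability that $0$ reaches $\partial\La_{n/10}$ is at most $\pi_p(r,n/10)\le1/2$ times the probability that it reaches $\partial\La_r$. Hence
\begin{equation}\label{eq:sandwich}
(1-p)\pi_p^{(2)}(n)\le\bP_p(\mathscr G')\le2g(p)\le2\pi_p^{(2)}(r).
\end{equation}
Three kinds of edges contribute to $g'$.
\begin{itemize}
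\item Open edges whose closure destroys one of the two arms.
\item Closed edges joining $K_0$ to $K_{e_1}$.
\item Other closed edges whose opening connects $0$ to $\partial\La_{n/10}$.
\end{itemize}
By Corollary~\ref{cor:piv}, the first two kinds contribute $\lx W_pg$. Opening an edge of the third kind gives a configuration in $\mathscr G'$ in which that edge is pivotal for $\{0\lr\partial\La_{n/10}\}$. So these contribute $\lx W_p\bP_p(\mathscr G')\le2W_pg$.

Thus $|g'|\lx W_pg$, and $g(p)\approx g(p_c)$ on $I$. By \eqref{eq:sandwich} we get $g(p)\gx\pi^{(2)}_{p_c}(\ell)$ and $\pi_p^{(2)}(n)\lx\pi^{(2)}_{p_c}(n/D)$. The second bound gives $W_p\lx W$ on $I$. Since $W_p$ is continuous in $p$, it follows that $I=[p_c-\eps,p_c+\eps]$ for large $\ell$.
\end{proof}

\section{Gluing inside the scaling window}\label{sec:gluing}

In this section $p$ is $\ell$-critical, and we drop it from the notation.

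\subsection{Clusters are sparse}

Let $N_s(S)$ be the set of vertices within distance $s$ of $S$. Call $S$ \textbf{sparse} if $|N_s(S)\cap\La_r(x)|\le Dr^d(s/r)^\rho$ for all $x$ and all $1\le s\le r\le\ell$.

\begin{lemma}\label{lem:sparse}
W.o.p., the intersection of each cluster with $\La_{2\ell}$ is sparse.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:count} with $n=r/s$, with $E(x,j)=\{\La_{3s}(sx)\lr\partial\La_{js}(sx)\}$ (the sure event if $j\le3$), and with $W=\ell^{o(1)}n^{d-\rho}$. After a union bound over translates, this proves the required estimate for clusters of diameter at least $10r$. A cluster of diameter $r'<10r$ is handled by the same estimate at scale $r'/10$, or trivially if $r'\le 10s$.
\end{proof}

An open path is unlikely to stay close to a sparse set.

\begin{lemma}\label{lem:shadow}
Let $r$ be mesoscopic and $\kappa=\ell^{-o(1)}$. There is a mesoscopic $s$ such that, for every sparse set $S$, the probability that $N_s(S)\cap\La_\ell$ contains an open path of diameter at least $r$ is at most $\kappa$.
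\end{lemma}

\begin{proof}
Let $m=r/D$ and $E=\{\La_m(z)\lr\partial\La_{r/3}(z)\tin N_s(S)\}$. Each translate of $E$ by a vector of $\La_m$ implies $\La_{2m}(z)\lr\partial\La_{r/4}(z)$, which has probability at most $1/2$. A given edge is relevant to a proportion at most $\alpha=D(s/m)^\rho$ of these translates. Finner's inequality gives $1/2\le(1-\bP(E))^{1/\alpha}$, so $\bP(E)\le\alpha$. Sum over $O((\ell/m)^d)$ choices of $z$ and take $s$ small enough.
\end{proof}

\subsection{Open paths are thick}

The \textbf{content} $\cH(S)$ of a finite set $S$ is the minimum of $\sum r_i^\rho$ over covers of $S$ by boxes of radii $r_i\ge1$. By Frostman's lemma, $S$ carries a probability measure $\mu$ with $\mu(\La_s(x))\le Cs^\rho/\cH(S)$ for all $x$ and $s\ge1$. If $\diam S=O(\ell)$, it satisfies
\begin{equation}\label{eq:energy}
\sum_{x,y}\mu(x)\mu(y)\langle x-y\rangle^{-\rho}\lx1/\cH(S).
\end{equation}

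\begin{lemma}\label{lem:hit}
Let $r\le\ell/D$, and let $S,S'\subseteq\La_{5r}$ be at distance at least $r$ from each other. Then $\bP(S\lr S'\tin\La_{Dr})\gx\cH(S)\cH(S')r^{-2\rho}$.
\end{lemma}

\begin{proof}
Let $\mu,\mu'$ be Frostman measures on $S,S'$, and let $Y=\sum\mu(x)\mu'(x')\mathbf 1(x\lr x'\tin\La_{Dr})$. Then $\bE Y\gx r^{-2\rho}$ by \eqref{eq:local}. If $x\lr x'$ and $y\lr y'$, then all four points have arms of length $r/3$, and the arms from $S$ are independent of those from $S'$. So $\bE Y^2\lx r^{-2\rho}/(\cH(S)\cH(S'))$ by \eqref{eq:pair} and \eqref{eq:energy}. Now use $\bP(Y>0)\ge(\bE Y)^2/\bE Y^2$.
\end{proof}

The following is a tortuosity estimate in the spirit of \cite{AB}, with the exponent needed for gluing.

\begin{prop}\label{prop:thick}
W.o.p., every open path $\Gamma$ in $\La_\ell$ satisfies $\cH(\Gamma)\gx(\diam\Gamma)^\rho$.
\end{prop}

\begin{proof}
The statement is trivial with exponent $0$ in place of $\rho$. We assume it with an exponent $\sigma<\rho$ and deduce it with exponent $\sigma'=\rho^2/(2\rho-\sigma)$. After $k$ steps the exponent is $\rho k/(k+1)$, so this suffices.

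Fix $b>0$ and $R\le\ell^{1-b}$. Put $j=\ell^{-b}R^{\rho/(2\rho-\sigma)}\le\ell^{-b}R$, and suppose $j\ge1$. Call a path \emph{thin} if it is sparse and has content at most $j^\rho$. Let $\mathcal N$ be a maximal $j$-separated subset of $\partial\La_R$, and put
\[
\varphi=\sum_{v\in\mathcal N}\bP\bigl(\text{a thin open path joins }\La_j\text{ to }\La_j(v)\bigr).
\]
Subpaths of thin paths are thin. By the BK inequality, the probability that $\La_\ell$ contains a thin open path of diameter at least $2kR$ is therefore at most $|\La_\ell|\varphi^k$. We will show $\varphi\le1/2$. Taking $k=\ell^b$ and using Lemma~\ref{lem:sparse}, it follows that w.o.p.\ all open paths in $\La_\ell$ of diameter $2\ell^bR$ have content at least $j^\rho=\ell^{-b\rho}R^{\sigma'}$. This also holds trivially when $j<1$. As $b$ is arbitrary, the induction step follows.

To bound $\varphi$ we remove the large clusters of an independent configuration. Let $J=j\ell^{o(1)}$ be a scale to be chosen, and colour each vertex green independently with probability $h=J^{\rho-d}$. For $v\in\mathcal N$, let $Z_v$ be the union of the clusters, in an independent copy of the percolation, of the green vertices outside $\La_J(v)$.

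We first check that a fixed thin path $\Gamma$ is likely to avoid $Z_v$. For $r\le j$, let $\Gamma'=\Gamma\cap\La_r(x)$. By sparseness, the vertices $z\in\La_{4r}(x)$ at distance of order $s$ from $\Gamma$ number $\lx r^d(s/r)^\rho$, and each is connected to $\Gamma'$ with probability $\lx s^{-\rho}$. Any other $z\in\La_J(x)$ is connected to $\Gamma'$ with probability $\lx r^\rho\|z-x\|^{-2\rho}$. Since $2\rho<d$,
\[
\bP(Z_v\cap\Gamma'\ne\emptyset)\lx\pi(r,J)+h\bigl(r^{d-\rho}+r^\rho J^{d-2\rho}\bigr)\lx(r/J)^\rho .
\]
Summing over a cover gives $\bP(Z_v\cap\Gamma\neq\emptyset)\lx(j/J)^\rho$. Also $Z_v$ meets $\La_{Dj}(v)$ with probability at most $\pi(Dj,J)$. Choose $J$ so that both probabilities are at most $1/4$. Then
\[
\varphi\le2\sum_{v\in\mathcal N}\bP\bigl(Z_v\cap\La_{Dj}(v)=\emptyset,\ \La_j\lr\La_j(v)\off Z_v\bigr).
\]

Condition on a value of $Z_v$ that avoids $\La_{Dj}(v)$, and let $z\in\La_j(v)$. By the induction hypothesis, w.o.p.\ every open crossing from $\partial\La_{3j}(v)$ to $\partial\La_{2j}(v)$ has content $\gx j^\sigma$. Lemma~\ref{lem:hit} and Theorem~\ref{thm:feng}, applied off $Z_v$ with $T=\{z\}$, give
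\[
\bP(\La_j\lr z\off Z_v\mid Z_v)\gx j^{\sigma-2\rho}\,\bP(\La_j\lr\La_j(v)\off Z_v\mid Z_v).
\]
The configuration off $Z_v$ has the same law whether or not it comes from the copy defining $Z_v$. So the expectation of the left side is the probability that $K_z$ meets $\La_j$ and has no green vertex outside $\La_J(v)$. Averaging over $z$ and summing over $v$,
\[
\varphi\lx j^{2\rho-\sigma-d}\ \bE\sum_{S}\ \sum_{z\in S\cap\La_{2R}}(1-h)^{|S\setminus\La_{2J}(z)|},
\]
where $S$ ranges over the clusters that join $\La_j$ to $\partial\La_{R/2}$.

By Lemma~\ref{lem:sparse}, w.o.p.\ $|S\cap\La_{2J}(z)|\le V:=D(2J)^{d-\rho}$ for all such $S$ and $z$. The inner sum is then at most $\sup_xxe^{-h(x-V)_+}\le V+1/h\lx j^{d-\rho}$. By the BK inequality, the expected number of clusters $S$ is at most $2\pi(j,R/2)$. Hence
\[
\varphi\lx j^{2\rho-\sigma-d}\,j^{d-\rho}\,(j/R)^\rho=\ell^{-b(2\rho-\sigma)},
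\]
which tends to zero.
\end{proof}

\subsection{Gluing and steering}

\begin{lemma}[Gluing at $z$ at scale $r$]\label{lem:glue}
Let $r\le\ell/D$. Let $H\supseteq\La_{Dr}(z)$ be a finite subset of $\Z^d$, or of a torus of side at least $10\ell$, and let $X,Y\subseteq H\setminus\La_{5r}(z)$. With all connections taken in $H$,
\[
\bP(X\lr Y)\gx\bP(X\lr\La_r(z))\,\bP(Y\lr\La_r(z))\qquad\text{and}\qquad\bP(X\lr z)\gx r^{-\rho}\,\bP(X\lr\La_r(z)).
\]
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:thick}, w.o.p.\ every open path from $\partial\La_{5r}(z)$ to $\La_r(z)$ has content $\gx r^\rho$ both in $\La_{2r}(z)$ and in $\La_{5r}(z)\setminus\La_{3r}(z)$. Let $\mathcal B$ consist of the paths that violate this.

If $\Gamma\notin\mathcal B$ runs from $X$ to $\La_r(z)$, then Lemma~\ref{lem:hit} and Theorem~\ref{thm:feng}, with source $Y$ and target $\Gamma$, give $\bP(Y\lr\Gamma)\gx\bP(Y\lr\La_r(z))$. A second application, with source $X$ and target $Y$, gives the first claim. The second claim needs only one application, with target $\{z\}$.
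\end{proof}

The reflection trick in the next proof is standard; compare \cite{Cerf}.

\begin{lemma}\label{lem:steer}
Let $m\le n/2$ be mesoscopic scales.
\begin{enumerate}[label=(\roman*)]
\item If $n\le\|v\|=O(n)$, then with probability $\gx1$ the boxes $\La_m$ and $\La_m(v)$ are connected within distance $n$ of the segment $[0,v]$.
\item There is $v\in\La_{10n}$ with $v_1\ge n$ such that $\bP\bigl(\La_m\lr\La_m(v)\tin\La_{10n}\cap\{x_1\ge-m\}\bigr)\gx1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i) we may assume $Dm\le n/1000$. Let $k\in[n/200,n/20]$. Since $\pi(m,k)\gx1$, symmetry and the pigeonhole principle give $z\in\La_k$ with $z_1=k$ and $\bP(\La_m\lr\La_m(z)\tin\La_k)\gx1$. Reflect in $\{x_1=k\}$ and glue at $z$. This shows $\bP(\La_m\lr\La_m(2ke_1)\tin\La_{3k})\gx1$.

A bounded number of such axis-parallel steps lead from $0$ to within distance $1$ of $v$, staying within $n/2$ of the segment and never returning to $\La_{n/200}$. Gluing them one after another, with $m/2$ in place of $m$, proves (i).

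For (ii), apply (i) to $2ne_1$ and consider a vertex of the path with least first coordinate. For some fixed $z\in\La_{3n}$ with $z_1\le2m$, this vertex lies in $\La_m(z)$ with probability $\gx1$. Keep the part of the path after it, and translate by $-z$.
\end{proof}

\section{Estimates outside the scaling window}\label{sec:outside}

Throughout this section we fix $0<c'\le c$ and suppose that
\begin{equation}\label{eq:setting}
W:=W_{p_c}(\ell)=\ell^d\pi^{(2)}_{p_c}(\ell)\qquad\text{and}\qquad\ell^{-c}\le\eps W\le\ell^{-c'} .
\end{equation}
Thus $\ell$ is slightly below the predicted correlation length at $p_c\pm\eps$. All the preceding results apply when $|p-p_c|\le\eps$. The main estimate is the following.

\begin{prop}[From pivotal boxes to pivotal edges]\label{prop:AG}
There is a mesoscopic $r_0$ with the following property. For $|p-p_c|\le\eps$, on any torus of side at least $10\ell$, and for all $x,y\notin\La_\ell$,
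\[
W\,\bP_p\bigl(x\nlr y,\ x\lr\La_{r_0},\ y\lr\La_{r_0}\bigr)\lx\sum_{e\subseteq\La_\ell}\bP_p(e\text{ is pivotal for }x\lr y).
\]
\end{prop}

The two clusters entering $\La_{r_0}$ need not look like a typical pair of neighbouring clusters, and we have no direct control on how they touch. We therefore attach to $K_y$ an appendage that contains a typical two-arm edge, and lead $K_x$ to that edge.

\subsection{A cluster that is accessible from both sides}

For a finite connected set $S$, let $\lambda(S)$ be the probability that $S$ is the vertex set of a cluster. Disjoint sets are simultaneously clusters with probability at least the product of their $\lambda$-values. Given that they are, the rest of the configuration is ordinary percolation. Let $\min S$ and $\max S$ be the lexicographically extreme points of $S$.

\begin{lemma}\label{lem:gadget}
For each mesoscopic $n\le\ell/100$ there is a mesoscopic $m^+\le n/100$ such that the following holds for each mesoscopic $m\le m^+/100$. Consider the pairs $(S,e)$, where $S\subseteq\La_n$ is connected with $\min S=0$, and $e$ is an oriented edge with $e^-\in S$ and $e^+\notin S$. There are points $z=z(S,e)\in\La_{25n}$ with $z_1\ge2n$ such that
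\[
\sum_{(S,e)}\lambda(S)\,\bP\Bigl(e^+\lr\La_m(z)\tin\bigl(\La_{30n}\cap\{x_1\ge-m\}\bigr)\setminus\bigl(S\cup\La_{m^+}\bigr)\Bigr)\gx W\ell^{-d}.
\]
\end{lemma}

\begin{proof}
Let $r=n/D$. By Proposition~\ref{prop:stab} and symmetry, there is a neighbour $v$ of $0$ such that the event
\[
\{r\le\Rad(K)<n/10,\quad v\lr\{x_1=n\}\tin\La_n\}
\]
has probability $\gx W\ell^{-d}$.

We first discard the part of this event on which $K_v$ meets $\La_s(\min K)$. Translating $\min K$ to the origin, we see that this part has probability at most
\[
\bE\bigl[N;\ \min K=0,\ r\le\diam K\le n,\ \La_s\lr\partial\La_{n/4}\off K\bigr],
\]
where $N$ counts the edges of $\La_\ell$ that join two distinct clusters of diameter at least $r$. By Corollary~\ref{cor:piv}(i), $N\lx W$ w.o.p. By the BK inequality, the expected number of clusters of diameter at least $r$ that meet $\La_{r/D}$ is at most $1$. Hence $\bP(\min K=0,\ r\le\diam K\le n)\lx\ell^{-d}$, and the last display is $\lx W\ell^{-d}\pi(s,n/4)$. The same bound holds for $\max K$. For a suitable mesoscopic $s\le n/10$, we therefore keep half the probability when we require $K_v$ to avoid $\La_s(\min K)\cup\La_s(\max K)$. Put $m^+=s/40$.

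Follow an open path from $v$ until its first coordinate equals $(\min K)_1-m$ or $(\max K)_1+m$. By the symmetry $x\mapsto-x$, we may assume the latter at the cost of a factor $2$. Translating $\min K$ to the origin, we obtain $\sum_{(S,e)}\lambda(S)\psi(S,e)\gx W\ell^{-d}$, where $\psi(S,e)$ is the probability that
\[
e^+\lr\{x_1=(\max S)_1+m\}\quad\tin\bigl(\La_{2n}\cap\{x_1\ge-m\}\bigr)\setminus(S\cup\La_s).
\]

It remains to extend this connection to the right. Fix $(S,e)$ and let $m'=m/(2D)$. With probability $\gx\psi(S,e)$, the connection ends in $\La_{m'}(z')$ for a fixed point $z'\notin\La_s$ of the hyperplane. Apply Lemma~\ref{lem:steer}(ii) from $z'$ with scales $m'$ and $s/20$. The resulting path lies to the right of $S$ and inside $\La_{s/2}(z')$, so it avoids $\La_{m^+}$. It ends near a point $z''$ with $z_1''\ge2m^++m$. Apply the lemma again from $z''$ with scales $m'$ and $2n$. This path lies to the right of both $S$ and $\La_{m^+}$. Gluing at $z'$ and $z''$ at scale $m'$ completes the proof.
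\end{proof}

\subsection{Proof of Proposition~\ref{prop:AG}}

Let $k=\lceil\sqrt{\log\ell}\,\rceil$, $r_0=10^{-k-2}\ell$ and $\kappa=\exp(-(\log\ell)^{3/4})$. Condition on $K_y=S$, where $S$ meets $\La_{r_0}$ and $x\notin S$, and put
\[
\phi(r)=\bP(x\lr\La_r\off S).
\]
The probability we must bound is $\sum_S\lambda(S)\phi(r_0)$. By Lemma~\ref{lem:sparse} we may assume that $S\cap\La_{2\ell}$ is sparse. We may also assume that
\[
\phi(r)\ge\kappa\,\phi(10r)\qquad\text{for some }r\in[r_0,\ell/1000],
\]
since otherwise $\phi(r_0)\le\kappa^k$ is negligible. Fix such an $r$ and write $\phi=\phi(10r)\ge\phi(r_0)$. The mesoscopic scales below are chosen one after another, and none of them depends on $S$ or $r$.

\medskip\noindent\textbf{Step 1: moving away from $S$.}
By Lemma~\ref{lem:shadow} there is a mesoscopic $s\le r_0$ such that $N_s(S)\cap\La_{2r}$ contains an open path of diameter $r$ with probability at most $\kappa/2$. This event is independent of $\{x\lr\La_{10r}\off S\}$. So, with probability at least $\kappa\phi/2$, the vertex $x$ is connected off $S$ to $\La_{2r}\setminus N_s(S)$. With $s'=s/(4D)$, there are therefore a point $z\in\La_{2r}\setminus N_s(S)$ and a number $\kappa'=\ell^{-o(1)}$, the latter independent of $S$, such that
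\begin{equation}\label{eq:leg0}
\bP(x\lr\La_{s'}(z)\off S)\ge\kappa'\phi .
\end{equation}

\medskip\noindent\textbf{Step 2: the remaining scales.}
Let $M=100d^2$. Choose a mesoscopic $t_0\le s'/(10M)$ with $\pi(3Mt_0,r_0)\le\kappa'/2$. By \eqref{C1} and Lemma~\ref{lem:sparse}, $\bE[|K|^{-1};\ t_0/D^2\le\diam K\le t_0]\gx\ell^{-d}$. Hence there is a mesoscopic $t\le t_0$ with
\begin{equation}\label{eq:spacer}
\sum\lambda(S')\gx\ell^{-d},
\end{equation}
where the sum is over connected sets $S'$ of diameter in $[t,2t]$, taken up to translation.

Let $n=t/(1000d)$, and let $m^+$ be given by Lemma~\ref{lem:gadget}. Choose a mesoscopic $m$ with $Dm=o(m^+)$ and $\pi(5Dm,m^+/2)\le1/2$.

\medskip\noindent\textbf{Step 3: returning towards $S$.}
By Lemma~\ref{lem:steer}(i), with probability $\gx1$ an open path in $\La_{7r}$ leads from $\La_{s'}(z)$ to within distance $t$ of $S$. Stop it when it first comes within Euclidean distance $3Mt/2$ of $S$. We obtain a point $z'\in\La_{8r}$, at Euclidean distance $\varrho\in[Mt,2Mt]$ from $S$, such that
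\begin{equation}\label{eq:leg2}
\bP\bigl(\La_{s'}(z)\lr\La_m(z')\text{ by a path at Euclidean distance at least }Mt\text{ from }S\bigr)\gx1.
\end{equation}
By independence, $x$ is connected off $S$ to $\La_{3Mt}(z')$ with probability at most $\phi\,\pi(3Mt,r)\le\kappa'\phi/2$. So \eqref{eq:leg0} gives
\begin{equation}\label{eq:leg1}
\bP\bigl(x\lr\La_{s'}(z)\off S\cup\La_{3Mt}(z')\bigr)\gx\phi .
\end{equation}

\medskip\noindent\textbf{Step 4: placing the appendage.}
The open Euclidean ball $B$ with centre $z'$ and radius $\varrho$ avoids $S$, and its boundary contains a point $w\in S$. Write $z'=w+\varrho u$. After applying a lattice symmetry, we may assume that all $u_i\ge0$ and $u_1\ge d^{-1/2}$.

By symmetry, \eqref{eq:spacer} remains true if we keep only those $S'$ that contain points $a,a'$ for which $v=a'-a$ has nonnegative coordinates and $v_1=\diam S'$. For these sets
\[
S'\subseteq\{x_1\le a_1'\},\qquad v\cdot u\ge t/\sqrt d,\qquad |v|_2\le2\sqrt d\,t .
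\]
Slide $S'$ by unit steps so that $a$ follows the segment from $z'$ to $w$. Stop when the distance from $S'$ to $S$ first equals $2m$, and then translate by an arbitrary vector of $\La_m$. The distance from $S'$ to $S$ is now between $m$ and $3m$. The total $\lambda$-weight of the sets $S'$ so obtained is $\gx m^d\ell^{-d}\gx1$.

The tip $a'$ is still well inside $B$. Indeed, $a=w+ju+O(m)$ with $0\le j\le3\sqrt d\,t$, because $S'$ is within $O(m)$ of the complement of $B$. Moreover
\[
|(j-\varrho)u+v|_2^2\le\varrho^2-\frac{\varrho t}{\sqrt d}+4dt^2\le\Bigl(\varrho-\frac t{4\sqrt d}\Bigr)^2 .
\]
It follows that $\La_{100n}(a')\subseteq B$.

Next take a pair from Lemma~\ref{lem:gadget}, together with its associated point. Translate them by $a'+3me_1$ plus an arbitrary vector of $\La_m$, and call the result $(S'',e,z'')$. Let $\psi$ be the corresponding probability in that lemma. For each $S'$ we have
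\begin{equation}\label{eq:weight}
\sum_{(S'',e)}\lambda(S'')\,\psi\gx m^d\,W\ell^{-d}\gx W.
\end{equation}
The set $S''$ and the region in which $e^+$ is connected to $\La_m(z'')$ both lie in $\La_{31n}(a')\cap\{x_1>a_1'\}$. In particular they avoid $S\cup S'$.

Choose $w_1,w_2\in m\Z^d$ such that $Q_1=\La_{5m}(w_1)$ meets $S$ and $S'$, and $Q_2=\La_{5m}(w_2)$ contains $a'$ and $\min S''$. Put $Q_i^+=\La_{m^+/2}(w_i)$. These two boxes are disjoint, and $Q_1^+$ avoids $\La_{50n}(a')$.

\medskip\noindent\textbf{Step 5: leading $x$ to $e^+$.}
Let $F=S'\cup S''\cup Q_1^+\cup Q_2^+$. This set lies in $\La_{3Mt}(z')$, and within Euclidean distance $5\sqrt d\,t$ of $S$. So the connections in \eqref{eq:leg1} and \eqref{eq:leg2} avoid $S\cup F$. The connection from $e^+$ to $\La_m(z'')$ avoids it too, because $Q_2^+\subseteq\La_{m^+}(\min S'')$.

The convex set $U=B\cap\{x_1>a_1'+3n/2\}$ avoids $S\cup F$. It contains $\La_{n/3}(z'')$. It also contains $\La_{n/3}(z')$, because $z_1'-a_1'\ge(\varrho-j)/\sqrt d-3t\ge t$. Since $n\le\|z'-z''\|=O(n)$, Lemma~\ref{lem:steer}(i) connects $\La_m(z')$ to $\La_m(z'')$ in $U$ with probability $\gx1$.

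Glue these four connections at $z$ at scale $s'$, and at $z'$ and $z''$ at scale $m$. This gives
\[
\bP(x\lr e^+\off S\cup F)\gx\phi\,\psi .
\]
Independently of this event, with probability at least $1/4$, neither box $\La_{5Dm}(w_i)$ is connected to $\partial Q_i^+$ off $S\cup S'\cup S''$. In that case the whole cluster of $x$ off $S\cup S'\cup S''$ avoids both boxes $\La_{5Dm}(w_i)$.

\medskip\noindent\textbf{Step 6: closing the two gaps.}
We now undo the conditioning. Fix an oriented edge $e$ of $\La_\ell$ and points $w_1,w_2\in m\Z^d\cap\La_{\ell/2}$ with $\|w_1-w_2\|\ge m^+$. Consider the event that
\begin{itemize}
\item $e^+\in K_x$, and $K_x$ avoids $\La_{5Dm}(w_1)\cup\La_{5Dm}(w_2)$;
\item the clusters $K_x,K_y,K_{e^-}$ are distinct, $K_y$ meets $Q_1$, and $K_{e^-}$ meets $Q_2$.
\end{itemize}
On this event let $N(e,w_1,w_2)$ be the number of further clusters that meet both $Q_1$ and $Q_2$, and off it let $N(e,w_1,w_2)=0$. Summing Step 5 over $(S'',e)$, $S'$ and $S$, and using \eqref{eq:weight}, we find
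\begin{equation}\label{eq:sumN}
\sum_{e,w_1,w_2}\bE N(e,w_1,w_2)\gx W\,\bP(x\nlr y,\ x\lr\La_{r_0},\ y\lr\La_{r_0}).
\end{equation}

To bound the left side from above, condition on $K_x$ instead, and let $\bP'$ denote percolation off $K_x$. Since $\bP'(Q_1\lr Q_2)\le1/2$, the BK inequality bounds the conditional expectation of $N$ by
\[
2\,\bP'(y\lr Q_1)\,\bP'(Q_1\lr Q_2)\,\bP'(Q_2\lr e^-).
\]
The boxes $\La_{5Dm}(w_i)$ avoid $K_x$. Also $e^-\notin\La_{25m}(w_2)$, since $e^-$ is adjacent to $K_x$. We may therefore glue at $w_1$ and $w_2$ at scale $5m$, and the product is $\lx\bP'(y\lr e^-)$. Thus
\[
\bE N(e,w_1,w_2)\lx\bP(x\lr e^+,\ y\lr e^-,\ x\nlr y).
\]
There are only $\ell^{o(1)}$ choices of $w_1,w_2$, so the proposition follows from \eqref{eq:sumN}.\qed

\subsection{A sharp threshold}

We now apply the OSSS inequality to boxes, in the manner of \cite{DRT}.

\begin{lemma}\label{lem:sharp}
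Fix $b\ge3c$ and let $q\in\{p_c,p_c+\eps\}$. If $\pi_q(2\ell,\ell^{1+b})\le\ell^{-3c}$, then $\pi_{q-\eps}(\ell^{1+2b})$ is negligible.
\end{lemma}

\begin{proof}
Let $n=\ell^{1+2b}$ and $y\in\partial\La_n$. For $p\in[q-\eps,q]$, let $P(p)$ be the probability that $0\lr y$ on the torus of side $4n$. Partition the edges into blocks along a grid of mesh of order $r_0$, so that each block lies in a box $\La_{r_0}(u)$. Treat each block as one coordinate, except that the blocks with $u\in\La_\ell$ are merged into one coordinate, as are those with $u\in\La_\ell(y)$.

Choose $j$ uniformly in $[n/3,2n/3]$ and explore, coordinate by coordinate, all the clusters that meet $\partial\La_j$. This determines whether $0\lr y$. A coordinate is queried only if one of its vertices is connected to $\partial\La_j$. This has probability at most $C\ell^{-b}+\pi_q(2\ell,\ell^{1+b})\le C\ell^{-3c}$.

The two merged coordinates have influence at most $2P$. Any other has influence at most $2\bP_p(0\nlr y,\ 0\lr\La_{r_0}(u),\ y\lr\La_{r_0}(u))$. Each edge lies in $\La_\ell(u)$ for $\ell^{o(1)}$ blocks, so by Proposition~\ref{prop:AG} and Russo's formula these influences sum to $\lx P'/W$. Since $P\le\ell^{-3c}$, the OSSS inequality yields $P\lx\ell^{-3c}P'/W$.

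By \eqref{eq:setting}, $P'\ge\ell^c\eps^{-1}(P-\zeta)$ for some negligible $\zeta$. Integrating gives $P(q-\eps)\le\zeta+\exp(-\ell^c)$. Now sum over $y\in\partial\La_n$.
\end{proof}

\begin{corollary}\label{cor:sharp}
There is $C=C(d,\rho)$ such that, for each fixed $A$ and all large $\ell$,
\[
\pi_{p_c-\eps}(r)\le r^{-A}\quad\text{for all }r\ge\ell^{1+Cc},\qquad\text{and}\qquad\pi_{p_c+\eps}(\ell^A)\ge\ell^{-\rho-4c}.
\]
\end{corollary}

\begin{proof}
By \eqref{H}, Lemma~\ref{lem:sharp} applies with $q=p_c$ and $b=4c/(\rho\wedge1)$. Together with the BK bound $\pi(kn)\le(|\partial\La_n|\,\pi(n))^k$, this gives the first claim.

For $q=p_c+\eps$, the conclusion of the lemma contradicts \eqref{H}, along any subsequence. Hence $\pi_q(2\ell,\ell^{1+b})>\ell^{-3c}$ eventually, for each $b\ge3c$. Cover $\La_{2\ell}$ by boxes of radius $\ell/D$ and apply the second part of Lemma~\ref{lem:glue}. This gives $\pi_q(\ell^{1+b}/2)\gx\ell^{-\rho-3c}$.
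\end{proof}

\subsection{Large finite supercritical clusters}

In this subsection $\bP=\bP_{p_c+\eps}$ and $\pi=\pi_{p_c+\eps}$.

\begin{prop}\label{prop:super}
There is $C=C(d)$ such that, for each fixed $A$ and all large $\ell$, we have $\bP(r\le\Rad(K)<\infty)\le r^{-A}$ for all $r\ge\ell^{1+Cc}$. Consequently $\theta(p_c+\eps)\ge\ell^{-\rho-5c}$.
\end{prop}

The strategy is that of \cite{Feng,KN}: find a scale at which $\pi$ is nearly constant, and steer connections through quarter-faces as in \cite{GM}. We need a quantitative form, which we obtain by induction on scales.

Let $\mathcal P$ be one of two classes: either all paths, or the \emph{thick} paths, meaning those whose subpaths of diameter $\ell$ all have content at least $\ell^\rho/D$. Define
\[
f(n)=\max\bigl\{\bP(\Gamma\nlr\La_n(v)\tin\La_{20dn}):\ \Gamma\in\mathcal P,\ \Gamma\subseteq\La_{5n},\ \diam\Gamma\ge n,\ v\in\La_{5n}\bigr\}.
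\]
Let $\zeta(n)$ be the probability that $\La_{20dn}$ contains an open path not in $\mathcal P$. For the first class $\zeta=0$. For the second, Proposition~\ref{prop:thick} shows that $\zeta(n)$ is negligible when $n$ is at most a fixed power of $\ell$.

\begin{lemma}\label{lem:boot}
There are $k$ and $f_0>0$, depending only on $d$, such that $f(kn)\le(f(n)+\zeta(kn))^2$ whenever $f(n)+\zeta(kn)\le f_0$.
\end{lemma}

\begin{proof}
Write $\bar f=f(n)+\zeta(kn)$, and take $\Gamma$ and $v$ as in the definition of $f(kn)$. In the grid $n\Z^d\cap\La_{6kn}$, at least $k$ points lie within distance $n$ of $\Gamma$, and at least $k$ points lie in $\La_{(k-1)n}(v)$. By the isoperimetric inequality in a box and Menger's theorem, these two sets are joined by at least $c_d\sqrt k$ vertex-disjoint grid paths.

Let $v_0,v_1,\dots$ be one of them, and let $X\subseteq\La_{2n}(v_0)$ be a subpath of $\Gamma$ of diameter $n$. We work within distance $20dn$ of the grid path. If $v_i\in\La_{5n}(v_0)$, then $\bP(X\nlr\La_n(v_i))\le\bar f$. If $v_i\notin\La_{4n}(v_0)$, then every path from $X$ to $\La_n(v_i)$ ends with a subpath of diameter $n$ in $\La_{2n}(v_i)$. In that case Theorem~\ref{thm:feng} gives $\bP(X\lr\La_n(v_i),\ X\nlr\La_n(v_{i+1}))\le2\bar f^{1/3}$.

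So the connection along one grid path fails with probability at most $Ck^d\bar f^{1/3}$. Each edge is relevant to a bounded number of the grid paths. By Finner's inequality, $f(kn)\le(Ck^d\bar f^{1/3})^{c_d'\sqrt k}$. Choose $k$ with $c_d'\sqrt k\ge9$, and then choose $f_0$ small.
\end{proof}

\begin{lemma}\label{lem:start}
For each $f_1>0$ there is $a=a(d,f_1)\in(0,1/4)$ with the following property. Fix $b\ge10c/a$, and if $\mathcal P$ is the class of all paths assume also $b\ge4\rho+20c$. Then for large $\ell$ there is $n\le4\ell^{1+b}$ with $f(n)\le f_1$.
\end{lemma}

\begin{proof}
Let $\kappa$ be a small constant, and choose $a$ with $\kappa^{2a}\ge1-\kappa$. Let $r$ maximize $r^a\pi(r)$ on $[\ell,\ell^{1+b}]$, so that
\begin{equation}\label{eq:flat}
\pi(j)\le(r/j)^a\pi(r)\qquad\text{for }\ell\le j\le r .
\end{equation}
Since $\pi(\ell)\le\ell^{-\rho+c}$, Corollary~\ref{cor:sharp} gives $(r/\ell)^a\ge\ell^{ab-5c}$, and hence $r\ge\ell^{1+b/2}$. Put $m=\kappa r$ and $s=\kappa^2r$. Then $\pi(r)\ge(1-\kappa)\pi(s)$.

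The \emph{quarter-faces} are the $N=d2^d$ images of $\{x\in\La_r:x_1=r,\ x_2,\dots,x_d\ge0\}$ under the lattice symmetries. For a quarter-face $F$ let $E_F=\{0\lr F\tin\La_r\}$, and let $\mathcal F$ be generated by the edges of $\La_s$. With probability at least $\pi(s)/2$, we have both $0\lr\partial\La_s$ and $\bP(0\nlr\partial\La_r\mid\mathcal F)\le2\kappa$. On this event, Harris' inequality gives $\bP(E_F^c\mid\mathcal F)\le\kappa':=(2\kappa)^{1/N}$ for some $F$. By symmetry, for \emph{every} $F$ the local event
\[
E_F^*=\{0\lr\partial\La_s,\ \bP(E_F^c\mid\mathcal F)\le\kappa'\}
\]
has probability at least $\pi(s)/(2N)$.

Let $\Gamma\in\mathcal P$ have diameter $m$. Choose $\lfloor m/2\ell\rfloor$ subpaths of diameter $\ell$ whose starting points are spaced $2\ell$ apart in one coordinate. Let $\mu$ be the average of their Frostman measures, and put $Y=\sum_x\mu(x)\mathbf 1(x+E_F^*)$. Only pairs $x,y$ with $\|x-y\|\le2s$ contribute to the variance of $Y$.
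\begin{itemize}
\item Pairs with $\|x-y\|\le3\ell$ contribute $O(\ell/m)$. For thick paths they contribute $\lx(\ell/m)\ell^{-2\rho}$, by \eqref{eq:pair} and \eqref{eq:energy}. For both classes this is $o(\pi(s)^2)$, by our assumptions on $b$.
\item Pairs at distance of order $j\in[3\ell,2s]$ have total weight $O(j/m)$, and each contributes at most $\pi(j/3)^2$. By \eqref{eq:flat}, the sum over dyadic $j$ is $O(\kappa\pi(s)^2)$.
\end{itemize}
So $Y\ge\bE Y/2$ with probability $1-O(\kappa)$. The part of $Y$ coming from points $x$ at which $x+E_F$ fails has mean at most $\kappa'\bE Y$. Therefore
\begin{equation}\label{eq:face}
\bP(x+E_F\text{ fails for all }x\in\Gamma)=O(\kappa').
\end{equation}

Now let $n=4r$, and take $\Gamma,v$ as in the definition of $f(n)$. Let $X$ be a subpath of $\Gamma$ of diameter $m$, and let $x_0\in X$. We may assume that $X$ avoids $\La_n(v)$. Put
\[
\Phi(x)=\sum_i(|x_i-v_i|-r)_+,\qquad A_j=\{x:\Phi(x)\le\Phi(x_0)-jr/2\}\cup\La_{2r}(v).
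\]
If $x\notin\La_{2r}(v)$, some quarter-face $F$ points towards $v$ in every coordinate, with its normal along the largest coordinate of $v-x$. Then $\Phi\le\Phi(x)-r/2$ on $x'+F$, for all $x'\in\La_m(x)$.

By \eqref{eq:face}, $\bP(X\nlr A_1)=O(\kappa')$. For $j\ge1$ the set $A_j$ is at distance at least $m$ from $X$, so \eqref{eq:face} and Theorem~\ref{thm:feng} give $\bP(X\lr A_j,\ X\nlr A_{j+1})=O(\kappa'^{1/3})$. All these connections take place in $\La_{20dn}$. Finally $A_j=\La_{2r}(v)$ for $j>80d$. So $f(n)=O(\kappa'^{1/3})$, which is at most $f_1$ when $\kappa$ is small.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:super}]
Let $r\ge n$. A path from $0$ to $\partial\La_r$ ends with a subpath of diameter $n$, and there is a box of radius $n$ outside $\La_r$ adjacent to its endpoint. Theorem~\ref{thm:feng} therefore gives
\begin{equation}\label{eq:radius}
\bP(\Rad(K)=r)\le f(n)^{1/3}+\zeta(r).
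\end{equation}
Apply Lemma~\ref{lem:start} with $f_1=(f_0\wedge1)/8$, and then iterate Lemma~\ref{lem:boot}.

For thick paths take $b=10c/a$. After $\lfloor c\log_k\ell\rfloor$ iterations we reach a scale $n\le\ell^{1+Cc}$ at which $f(n)$ is negligible. So \eqref{eq:radius} is negligible for all $r$ between $\ell^{1+Cc}$ and any fixed power of $\ell$.

For the class of all paths we obtain $f(k^in)\le2^{-2^i}$ for all $i$, where $n$ is at most a fixed power of $\ell$. So \eqref{eq:radius} decays as a stretched exponential in $r$ once $r$ exceeds a fixed power of $\ell$.

Summing over $r$ proves the first claim. The second follows from the first and Corollary~\ref{cor:sharp}.
\end{proof}

\section{Completing the proof}\label{sec:completing}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $\eps=|p-p_c|$ and $L_\eps=L(p)$.

We first claim that $W_{p_c}(\ell)\ge\ell^{\rho/2}$ for large $\ell$. Otherwise Proposition~\ref{prop:stab} would give $\theta(p_c+\ell^{-3\rho/4})\lx\ell^{-\rho}$ along a sequence. This contradicts the mean-field bound, by which $\theta(p)$ is at least a constant multiple of $p-p_c$ \cite{Gri}. Hence $\eps^{-1/d}\le L_\eps\le2\eps^{-2/\rho}$ for small $\eps$.

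Fix $s\in(0,1/4)$ and let $\ell=L_{\eps^{1-s}}$. By minimality, $W_{p_c}(\ell)=\ell^d\pi^{(2)}_{p_c}(\ell)\in[\eps^{s-1},2^d\eps^{s-1}]$. So \eqref{eq:setting} holds with $c=2ds$ and some $c'>0$. Next we show that
\begin{equation}\label{eq:compare}
\ell\le L_\eps\le\ell^{1+Cs}.
\end{equation}
The first inequality is immediate. For the second, note that \eqref{eq:setting} also holds with $\eps^{1+s}$ in place of $\eps$ and with $c=4ds$, both at scale $\ell$ and at scale $L_\eps$. At the parameter $p_c-\eps^{1+s}$, the one-arm probability to distance $L_\eps$ is thus $L_\eps^{-\rho+o(1)}$ by Proposition~\ref{prop:stab}. To distance $\ell^{1+Cs}$ it is negligible, by Corollary~\ref{cor:sharp}. This proves \eqref{eq:compare}. Since $s$ is arbitrary, it now suffices to prove the estimates in terms of $\ell$.

\emph{Density and radius.} We have $\ell^{-\rho-5c}\le\theta(p_c+\eps)\le\pi_{p_c+\eps}(\ell)\lx\ell^{-\rho}$. The bound on large radii is Corollary~\ref{cor:sharp} and Proposition~\ref{prop:super}. For $r\le\ell/D$, the probability $\bP_p(r\le\Rad(K)<\infty)$ lies between $\pi_p(r)-\pi_p(Dr)\ge\pi_p(r)/2$ and $\pi_p(r)$, and $\pi_p(r)\approx r^{-\rho}$.

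\emph{Small volumes.} Let $n=r^{d-\rho}$ with $r\le\ell$. Markov's inequality gives
\[
\bP_p(|K|\ge n)\le\pi_p(r)+\frac1n\sum_{x\in\La_r}\tau_p(x)\lx r^{-\rho}.
\]
For the lower bound, suppose $r\le\ell^{1-b'}$ for a fixed $b'>0$. Let $Y=|K\cap\La_R|\mathbf 1(|K|<\infty)$, where $R=r\ell^{o(1)}$. By \eqref{eq:local}, $\bE_pY\gx R^{d-2\rho}$. By the upper bound just proved, $\bE_p[Y;Y<n]\le\bE_p[|K|\wedge n]\lx r^{d-2\rho}$. So $\bE_p[Y;Y\ge n]\gx R^{d-2\rho}$ for a suitable choice of $R$. By Lemma~\ref{lem:sparse}, $Y\lx R^{d-\rho}$ w.o.p. Hence $\bP_p(Y\ge n)\gx r^{-\rho}$.

\emph{Large volumes.} Let $n=\ell^{d-\rho}y$ with $y\ge\ell^b$, and put $r=\ell y^{1/(2d)}\ge n^{1/(2d)}$. If $s$ is small in terms of $b$, the radius bound shows that $\bP_p(r\le\Rad(K)<\infty)$ is smaller than any power of $n$. The event $|K\cap\La_r|\ge n$ is impossible if $y>9^d\ell^{2\rho}$. Otherwise it has negligible probability, since by Lemma~\ref{lem:sparse} we have $|K\cap\La_r|\lx\ell^{d-\rho}y^{1/2}$ w.o.p.
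\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Integrating the tails in Theorem~\ref{thm:main} gives the formula for $m_k$. It also gives $\bE_p[\Rad(K)^j;|K|<\infty]=L^{j-\rho+o(1)}$ for $j>\rho$.

Let $j=d-\rho+2$. Since $|K|\Rad(K)^2\le|K|^{j/(d-\rho)}+\Rad(K)^j$, we obtain $\xi^2m_1\le L^{d-2\rho+2+o(1)}$. The matching lower bound follows from \eqref{eq:local} and \eqref{eq:compare}. The argument for small volumes applies at $p_c$ itself and gives the value of $\delta$.

Each of $\theta$, $\xi$, $m_1$ and $m_{k+1}/m_k$ is thus a nonzero power of $L(p)$, up to a factor $L(p)^{o(1)}$. If one of them has an exponent on one side of $p_c$, then $L(p)=|p-p_c|^{-\nu+o(1)}$ on both sides, for some $\nu$. Then $\nu'=\nu$, $\beta=\rho\nu$, $\gamma=\gamma'=(d-2\rho)\nu$ and $\Delta=\Delta'=(d-\rho)\nu$. These identities imply \eqref{eq:relations}. The last claim follows from the definition of $L(p)$.
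\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:eta}]
We use Gladkov's inequality \cite{Gla}, which states that
\[
\bP(x\lr y\lr z)^2\le8\,\tau(x-y)\,\tau(y-z)\,\tau(z-x).
\]
Let $\Gamma$ be a path of diameter at least $r$, all of whose vertices are at distance of order $r$ from $z$. Choose $y_1,\dots,y_r\in\Gamma$ with $\|y_i-y_j\|\ge|i-j|$. At $p_c$, the number of these points connected to $z$ has mean $r^{1-2\rho+o(1)}$. Since $\rho\le1$, its second moment is at most
\[
r^{-2\rho+o(1)}\sum_{i,j}(1+|i-j|)^{-\rho}=r^{2-3\rho+o(1)}.
\]
So $\bP_{p_c}(z\lr\Gamma)\ge r^{-\rho-o(1)}$.

Apply Theorem~\ref{thm:feng} with $(X,A,T)=(\{0\},\partial\La_R,\{2Re_1\})$, and with $(X,A,T)=(\partial\La_R,\La_r,\{0\})$ for $R\ge2r$. This gives
\[
\tau_{p_c}(2Re_1)\ge R^{-\rho-o(1)}\pi_{p_c}(R)\qquad\text{and}\qquad\pi_{p_c}(R)\ge r^{-\rho}R^{-o(1)}\pi_{p_c}(r,R).
\]
Together these prove \eqref{H}.
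\end{proof}

\section{Perspectives}\label{sec:persp}

We close with three things that this paper does not do.
\begin{enumerate}[leftmargin=*]
\item We expect \eqref{H} to follow from $\tau_{p_c}(x)=\|x\|^{-2\rho+o(1)}$ whenever $\rho\le d/3$. We can prove this only for $\rho\le1$, which excludes the values predicted for $d=5,6$. The obstacle is that Proposition~\ref{prop:thick} uses the bound on annuli.
\item Our estimates hold up to factors $L^{o(1)}$. For $d\le5$ one expects bounds up to constants, with exponential decay of the radius in $r/L$ as in \cite{Hut}. We prove only superpolynomial decay, and our $\nu'$ is defined through the second moment of $\|x\|$.
\item We say nothing about the relation $2-\alpha=d\nu$ for the free energy. It would require showing that a certain signed amplitude does not vanish.
\end{enumerate}

\section*{Glossary of notation}
\begin{itemize}[leftmargin=3cm,itemsep=0pt]
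\item[$\lx,\ \approx$] Comparison up to a factor $\ell^{o(1)}$ and a negligible additive error.
\item[$D$] A sufficiently large function of the form $\ell^{o(1)}$.
\item[$\pi_p,\ \pi_p^{(2)},\ \tau_p$] The one-arm, two-arm and two-point probabilities.
\item[$W_p,\ W$] The bound on the number of pivotal edges at scale $\ell$, and its value at $p_c$.
\item[$\cH(S)$] The $\rho$-dimensional content of $S$.
\item[$\lambda(S)$] The probability that $S$ is the vertex set of a cluster.
\end{itemize}

\end{document}
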